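\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfW}{\mathsf{W}}
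\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\title{Mixing rates of isometric extensions of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how fast the ergodic components of an arbitrary smooth isometric extension of a volume-preserving Anosov flow mix. We give necessary and sufficient conditions for mixing, for rapid mixing and for stretched exponential mixing, with no accessibility, contact or pinching assumption. In the last case the rate is exponential as soon as the monodromy of a flat semisimple quotient has a spectral gap. Removing this hypothesis is equivalent to the spectral gap conjecture for dense subgroups of compact semisimple Lie groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

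Let $(\varphi_t)_{t\in\R}$ be a $C^\infty$ Anosov flow on a closed connected manifold $M$, preserving a smooth probability measure. Let $E\to M$ be a Riemannian fiber bundle with closed fiber $F$, and let $(\Phi_t)_{t\in\R}$ be a smooth extension of the flow to $E$ which acts by isometries between fibers. Following Brin \cite{Bri75}, Lefeuvre \cite{Lef23} describes its ergodic decomposition by means of the transitivity group $H\leqslant\mathrm{Isom}(F)$. The bundle of isometries $F\to E_x$ has a smooth invariant principal $H$-subbundle $Q$ on which the flow is ergodic \cite[\S3.3]{Lef23}. Thus $E=Q\times_HF$ is a disjoint union of ergodic manifolds
\[
Y=Q/K,
\]
one for each $H$-orbit $H/K$ in $F$. For a principal orbit, the main theorem of \cite{Lef23} shows that $Y$ is mixing if the base is mixing and $H/K$ admits no Riemannian submersion onto a circle. This condition is not necessary, and it gives no rate.

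We fix any component $Y$, principal or not, with its invariant smooth probability measure, and set $C_t(f,g):=\int f\circ\Phi_t\cdot\overline g-\int f\int\overline g$. We say that $Y$ \emph{mixes at rate $a(t)$} if there are $k$ and $C$ such that
\begin{equation}\label{eq:rate}
|C_t(f,g)|\leq C\,a(t)\,\|f\|_{C^k}\|g\|_{C^k},\qquad t\geq1,\quad f,g\in C^\infty(Y).
\end{equation}
It is \emph{rapid mixing} if it mixes at rate $t^{-n}$ for every $n$.

Let $H_0$ be the identity component of $H$, and $K_0:=K\cap H_0$, with Lie algebras $\fh$ and $\fk$. The manifold $M_0:=Q/H_0$ is a connected finite cover of $M$. To record time together with the rotation of the fiber, we put
\[
G:=H_0\times\R,\qquad P:=Q\times\R,\qquad\Psi_t(q,s):=(\Phi_tq,s+t).
\]
Then $P$ is a principal $G$-bundle over $M_0$. We give the Lie algebra $\fg$ of $G$ an invariant product metric and denote its center by $\fz$. A path in $M_0$ is \emph{admissible} if it consists of finitely many arcs of stable leaves, unstable leaves and orbits. It lifts to $P$ along the strong leaves and the orbits of $\Psi$, so an admissible loop has a holonomy in $G$. We use the following data, see \S\ref{ss:holonomy}:
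\begin{itemize}
\item the ideal $\fb\subset\fg$ spanned by the logarithms of the holonomies of arbitrarily small stable--unstable quadrilaterals;
\item the holonomies $\gamma_1,\dots,\gamma_p\in G$ of admissible loops generating $\pi_1(M_0)$;
\item the adjoint group $S$ of the semisimple algebra $\fg/(\fb+\fz)$. Holonomy induces a homomorphism $\varrho:\pi_1(M_0)\to S$ with dense image.
\end{itemize}
We say that $\varrho$ has a \emph{spectral gap} if its image has no almost invariant vectors in the space $L^2_0(S)$ of functions of mean zero. Finally, let $\mc X$ be the group of unitary characters of $G$ which are trivial on $K_0$. For $\chi\in\mc X$, put $|\chi|:=|\dd\chi|$ and
\[
\kappa(\chi):=\Big(\big|\dd\chi|_{\fb}\big|^2+\sum_j|\chi(\gamma_j)-1|^2\Big)^{1/2}.
\]

Our result is the following.

\begin{theorem*}
For every ergodic component $Y$ as above:
\begin{enumerate}[(a)]
\item \emph{Mixing:} $Y$ is mixing if and only if $\kappa(\chi)>0$ for all $\chi\in\mc X\setminus\{1\}$.
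\item \emph{Rapid mixing:} $Y$ is rapid mixing if and only if it mixes at rate $t^{-\beta}$ for some $\beta>0$, if and only if there are $c,A>0$ such that
\begin{equation}\label{eq:dioph}
\kappa(\chi)\geq c|\chi|^{-A}\qquad\text{for all }\chi\in\mc X\text{ with }|\chi|\geq1.
\end{equation}
\item \emph{Stretched exponential mixing:} If
\begin{equation}\label{eq:span}
\fb+\fk+[\fg,\fg]=\fg,
\end{equation}
then $Y$ mixes at rate $\exp(-ct^{1/3})$ for some $c>0$. If \eqref{eq:span} fails, then for each $k$ there is $\beta$ such that \eqref{eq:rate} is false for $a(t)=t^{-\beta}$.
\item \emph{Exponential mixing:} If \eqref{eq:span} holds and $\varrho$ has a spectral gap, in particular if $S$ is trivial, then $Y$ mixes at rate $e^{-ct}$ for some $c>0$.
\end{enumerate}
\end{theorem*}

Some comments are in order.

(1) The hypothesis on the fiber in \cite{Lef23} implies $\fk+[\fh,\fh]=\fh$, since a nontrivial character of $H_0$ which is trivial on $K_0$ gives a Riemannian submersion onto a circle. Under this hypothesis, \eqref{eq:span} only says that $\fb\not\subset\fh$, that is, that the strong foliations of the base are not jointly integrable. Over such a base, mixing in \cite{Lef23} thus improves to the rate $\exp(-ct^{1/3})$.

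(2) Part (d) contains the case $\fb=\fg$, hence the base flow itself when it is not jointly integrable. The group $S$ is also trivial when $\pi_1(M)$ has no non-abelian free subgroup, by the Tits alternative. The spectral gap holds when $\pi_1(M)$ has property (T), and when $S$ is simple and $\varrho$ has algebraic entries \cite{BG12,BdS16}.

(3) The slow regimes do occur. Lift the geodesic flow of a closed hyperbolic surface to a flat circle bundle with monodromies $e^{2\pi i\alpha_j}$, some $\alpha_j$ being irrational. Then $\fb=0\oplus\R$, and $\kappa(n,\lambda)$ is comparable to $|\lambda|+\max_j\dist(n\alpha_j,\Z)$. The extension is mixing, but never at a stretched exponential rate. It is rapid mixing if the vector $(\alpha_j)$ is Diophantine, and has no polynomial rate otherwise.

(4) Parts (a)--(c) are equivalences, whereas (d) is not. One expects \eqref{eq:span} to be equivalent to exponential mixing, and we do not prove this. We show in \S\ref{ss:flat} that it is true for all extensions if and only if the spectral gap conjecture is true. Nor do we prove that the gap is necessary for each individual flow.

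\medskip

Let us compare with earlier work. Exponential mixing of Anosov flows was obtained by Dolgopyat \cite{Dol98} for $C^1$ strong foliations, by Liverani \cite{Liv04} for contact flows, and by Tsujii and Zhang \cite{TZ23} in dimension three. For extensions of hyperbolic maps, Dolgopyat \cite{Dol02} related rapid mixing to a Diophantine property of Brin's group, and (b) is a counterpart of this for flows. Criteria such as (a) are classical, see \cite{Bri75,PP90}. Sufficient conditions for rapid mixing of extensions of flows were given by Ceki\'c and Lefeuvre \cite{CL24}, Pollicott and Zhang \cite{PZ24}, and Zhang \cite{Zha24}. They cover ergodic semisimple extensions of a base which is not jointly integrable, and \cite{CL24} also reduces rapid mixing to the abelian quotient. Siddiqi \cite{Sid19} proved exponential mixing under local accessibility and $C^1$ regularity of the foliations.

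The closest result is that of Wu \cite{Wu26}, who proves that ergodic frame flows in negative curvature mix exponentially. Three steps below have counterparts in his paper: the polynomial lower bound for holonomy obtained by producing a smooth flat quotient (\S\ref{ss:lower}), the control of most scales by jets of bounded order (\S\ref{ss:regular}), and cancellation on rectangles of many shapes (\S\ref{ss:scalar}), which is also related to \cite{DJ18}. For frame flows, the geometry rules out flat quotients. Here they are allowed, and they decide the rate. We use no result of \cite{Wu26}. The majorants of \S\ref{ss:scalar} go back to \cite{Dol98}. The use of highest weight vectors in \S\ref{ss:nonabelian}, in place of a product theorem, is in the spirit of \cite{CL24}. The exponent $1/3$ comes from Varj\'u's theorem \cite{Var13}.

\medskip

\noindent\textbf{Notations:} Constants $C,c>0$ may change from line to line and never depend on the representation. We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. The strong and weak leaves are $W^{s},W^u$ and $W^{ws},W^{wu}$, and $W^u_r(q)$ is a disc of radius $r$. The number $\vartheta<1$ is a fixed contraction rate for the strong leaves. The $m$-jet of $\zeta$ at $p$ is $j^m\zeta(p)$.

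\section{Preliminaries}

From now on we write $M,H,K$ for $M_0,H_0,K_0$, so that $H$ is connected. Upper bounds for correlations on $Q/K_0$ pass to its quotient $Y$. The original group $K$ is only needed in \S\ref{ss:slow}.

\subsection{Holonomy}\label{ss:holonomy}

The strong foliations of $\Psi$ have $C^\infty$ leaves, whose jets depend H\"older continuously on the point \cite{HPS77}. Volume disintegrates along them with densities which are smooth along the leaves \cite{LMM86}. Together with the smooth foliation by orbits of $\Psi$ and $G$, they form three complementary foliations of $P$. Let $\Theta$ be the $\fg$-valued connection form which vanishes on the strong leaves and on the orbits of $\Psi$. It is H\"older, equivariant and flow-invariant.

We use the following Fourier argument, as in \cite{LMM86}. Let $\psi$ be supported in a small chart. Assume that for each of the three foliations there is a measurable function, supported in the chart and $\delta$-close to $\psi$, whose derivatives along the leaves up to order $k$ are bounded by $A$. Any frequency $\xi$ is uniformly nonstationary along one of the foliations, so integration by parts along its leaves gives
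\begin{equation}\label{eq:fourier}
|\widehat\psi(\xi)|\leq C_k\big(A(1+|\xi|)^{-k}+\delta\big).
\end{equation}

By ergodicity, almost every point of $Q$ has a dense forward orbit. The set of such points is $H$-invariant and saturated by weak stable leaves. Hence \emph{every unstable disc in $Q$ contains a point with dense forward orbit}, and similarly in reversed time.

Let $q\in P$ lie over $z\in M$. Near $z$, orbits are labelled by pairs $(x,y)\in W^u_{\mathrm{loc}}(z)\times W^s_{\mathrm{loc}}(z)$, the pair $(x,y)$ standing for $W^{ws}_{\mathrm{loc}}(x)\cap W^{wu}_{\mathrm{loc}}(y)$. There are two local sections through $q$. The first, $\sfs$, is parallel along $W^u(z)$ and along all weak stable leaves. The second, $\sfs^u$, is parallel along $W^s(z)$ and along all weak unstable leaves. The holonomy $h=h_q$ of quadrilaterals is defined by
\[
\sfs^u=\sfs\cdot h(x,y).
\]
It is H\"older. For another corner $z_0=(x_0,y_0)$, write $h_{z_0}:=h_{\sfs(z_0)}$. Comparing the sections gives
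\begin{equation}\label{eq:corner}
h_{z_0}(x,y)=h(x_0,y_0)\,h(x,y_0)^{-1}\,h(x,y)\,h(x_0,y)^{-1}.
\end{equation}
The span of all $\log h_q(x,y)$, with $q\in P$ and $x,y$ within $r$ of the corner, is independent of $r$ for small $r$. This is $\fb$. It is $\Ad$-invariant, so it is the sum of $\fb\cap\fz$ and of some simple ideals $\fg_j$ of $\fg$. Let $B$ be the corresponding connected normal subgroup, which need not be closed, and let $\Gamma$ be the group generated by $B$ and the $\gamma_j$.

\begin{lemma}\label{lem:hol}
The holonomy of an admissible loop belongs to $\Gamma$, and its class modulo $B$ depends only on the homotopy class of the loop. The endpoints of lifts of admissible paths from a given point of $P$ project to a dense subset of $Q$, and $\Gamma$ projects densely to $H$.
\end{lemma}

\begin{proof}
Parallel transport along admissible paths in a small box preserves the sets $\sfs Bg$, $g\in G$, because $h$ takes values in $B$. Nearby points are joined by short admissible paths, so these sets define a flat structure on $P/B$. This gives the first assertion. The set of endpoints is flow-invariant and projects onto $M$, so its projection to $Q$ contains a dense orbit. Over a box around the base point it is contained in $\sfs\Gamma$, which gives the last assertion.
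\end{proof}

In particular $\varrho$ is well defined and has dense image.

\subsection{The symbolic model}

We fix a Markov family of small rectangles $R_i$, each a union of local strong stable leaves through a piece of unstable leaf, with a mixing subshift $(\Sigma,T)$ and return time $\tau$, see \cite{Rat73,BR75,PP90}. The volume is the suspension of a Gibbs measure $\mu$. We write $\omega=(x,y)\in\Sigma_i^+\times\Sigma_i^-$ when $\omega_0=i$, where $x=(\omega_j)_{j\geq0}$ and $y=(\omega_j)_{j\leq0}$, and we identify $x,y$ with points on the two sides of $R_i$. On $\Sigma^+_i\times\Sigma^-_i$, the measure $\mu$ has a positive H\"older density with respect to the product of its normalized marginals $\mu^\pm$. These have bounded distortion and are comparable to Lebesgue measure on the sides.

A \emph{cell} of depth $|I|=n$ is a subset $I\subset\Sigma^+_i$ obtained by fixing $\omega_0,\dots,\omega_n$. Cells $J\subset\Sigma_i^-$ are defined similarly. Subcells one level deeper have conditional probability bounded below. Since rectangles have interior, a product of cells of depth at most $n$ contains a full product $W^u_r(z)\times W^s_r(z)$ with $r\gtrsim e^{-Cn}$.

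We use Azuma's inequality in the following form. Let $A_n$ be an event determined by the cell of depth $n+\ell$, and let $p_n$ be its conditional probability given the cell of depth $n$. For fixed $\ell$ and $\delta>0$,
\begin{equation}\label{eq:azuma}
\Big|\sum_{n\leq N}(\mathbf 1_{A_n}-p_n)\Big|\leq\delta N\quad\text{outside a set of measure }Ce^{-cN}.
\end{equation}
The same holds inside a given cell, and for pairs of cells.

Choose the lifts $q_i$ of the corners of the $R_i$ by transporting one base point along admissible paths. They give $\sfs$, $\sfs^u$ and $h$ as functions on $\Sigma$. Define $\mathsf c$ by $\Psi_{\tau(\omega)}\sfs(\omega)=\sfs(T\omega)\mathsf c(\omega)$. By the Markov property, $\mathsf c$ depends only on $x$, and the analogous cocycle $\mathsf c^u$ for $\sfs^u$ depends only on $(\omega_j)_{j\leq1}$. Moreover $\mathsf c=(h\circ T)\,\mathsf c^u\,h^{-1}$, and $\mathsf c\in\Gamma$ by Lemma \ref{lem:hol}. We use the symbolic metric $d$ with a parameter $\theta_0<1$ for which all these functions and densities are Lipschitz. With $\mathsf c_n:=(\mathsf c\circ T^{n-1})\cdots\mathsf c$, the last identity gives
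\begin{align}
\mathsf c(x)\mathsf c(x')^{-1}&=\exp\xi,&&\xi\in\fb,\ |\xi|\lesssim d(x,x'),\quad\text{if }x_0x_1=x_0'x_1',\label{eq:lipc}\\
\mathsf c_n(T^{-n}(x,y))&=h(x,y)\exp(\xi)\,g_n(y),&&\xi\in\fb,\ |\xi|\lesssim\theta_0^n,\label{eq:factor}
\end{align}
where $g_n(y)\in G$ does not depend on $x$.

\subsection{Representations}

An irreducible unitary representation of $G$ has the form $\sigma(k,t)=e^{i\lambda t}\pi(k)$. Let $\eta\in\fg^*$ be its highest weight, extended by zero on the root spaces, and put $|\sigma|:=|\eta|$. For an orthonormal basis $(\xi_l)$ of $\fb$, the operator $-\sum\dd\sigma(\xi_l)^2$ is a scalar $\Lambda^2=\Lambda(\sigma)^2$. We have $\|\dd\sigma(\xi)\|\leq\Lambda|\xi|$ on $\fb$, and $\Lambda\asymp|\eta|_\fb|$ when $\Lambda$ is large. We extend the definition of $\kappa$ by
\[
\kappa(\sigma)^2:=\Lambda(\sigma)^2+\min_{|v|=1}\sum_j|\sigma(\gamma_j)v-v|^2.
\]

\begin{lemma}\label{lem:varju}
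If $\dim\sigma\geq2$, then $\kappa(\sigma)\gtrsim1/\log(2+|\sigma|)$. If moreover $\varrho$ has a spectral gap, then $\kappa(\sigma)\gtrsim1$.
\end{lemma}

\begin{proof}
If $\dd\sigma$ is nontrivial on $\fb\cap[\fg,\fg]$, then $\Lambda\gtrsim1$. Otherwise $\sigma\otimes\overline\sigma$ factors through $S$. For a unit vector $v$, the component $u$ of $v\otimes\overline v$ orthogonal to the invariant line has norm at least $1/\sqrt2$, and $\gamma_j$ moves it by at most $2|\sigma(\gamma_j)v-v|$. This gives the second claim. For the first, let $\nu$ be the lazy symmetric random walk on the images of the $\gamma_j$, which generate a dense subgroup of $S$. By \cite[Theorem 6]{Var13}, every nontrivial irreducible representation $\pi'$ of $S$ with highest weight of norm at most $R\geq2$ satisfies $\|\pi'(\nu)\|\leq1-c\log^{-2}R$. Apply this to $u$, with $R\asymp2+|\sigma|$.
\end{proof}

\section{Cancellation on rectangles}\label{s:cancel}

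We fix a symbol $i$ and work on $\Sigma_i^+\times\Sigma_i^-$ with the measure $\mu^+\otimes\mu^-$. This section proves the following estimate. It is important that only $\Lambda$, and not $|\sigma|$, appears in it.

\begin{proposition}\label{prop:main}
The operator $\mc Kg(x):=\int\sigma(h(x,y))g(y)\,\dd\mu^-(y)$ has norm at most $C\Lambda(\sigma)^{-c}$ from $L^2(\mu^-)$ to $L^2(\mu^+)$.
\end{proposition}

\subsection{A lower bound for the holonomy}\label{ss:lower}

\begin{lemma}\label{lem:nonflat}
Let $\mc N$ be a $C^\infty$-bounded family of functions near $1\in G$ with $|\dd f(1)|_\fb|\geq1$. There is $C$ such that for all $f\in\mc N$, $q\in P$ and small $r$, one can find $x,y$ within $r$ of the corner, and $g$ within $r$ of $1$, such that $|f(h_q(x,y)g)-f(g)|\geq r^C$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of triples $(f,q,r)$, with $r\to0$, along which all these differences are $O(r^\infty)$, meaning $O(r^n)$ for each $n$. We may assume that $\eta_0:=\dd f(1)$ converges to some $\eta_\infty$, which is nonzero on $\fb$.

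\emph{Step 1: smoothing.} Put $\psi^s(\sfs g):=f(g)$ and $\psi^u(\sfs^ug):=f(g)$. These functions are uniformly H\"older, constant along orbits and smooth along fibers. They are constant along stable and unstable leaves respectively, and they differ by $O(r^\infty)$ on a ball of radius $cr$ about $q$. Cut $\psi^s$ off at scale $r$, apply \eqref{eq:fourier}, and truncate smoothly at frequency $r^{-n}$, where $n\to\infty$ slowly. We obtain a function $\psi$ with $\|\psi\|_{C^k}\leq r^{-C_k}$ for each $k$, and $\psi=\psi^s+O(r^\infty)$ on a smaller ball of radius $cr$. Interpolation along the leaves of the three foliations gives, on such a ball,
\begin{equation}\label{eq:dpsi}
\dd\psi=\langle\eta(\cdot),\Theta\rangle+O(r^\infty),
\end{equation}
where $\eta(\cdot)$ is the vertical derivative of $\psi$. Moreover $\eta(\cdot)=\eta_0+O(r^\infty)$ on $W^u_{cr}(q)\cup W^s_{cr}(q)$.

\emph{Step 2: regularity.} Let $\fm\subset\fg^*$ be the $\Ad^*$-invariant space of those $\eta$ for which $\langle\eta,\Theta\rangle$ is smooth. Suppose that unit covectors $\eta_1$ converge to $\eta$, and that on both discs $\langle\eta_1,\Theta\rangle$ is $O(r^\infty)$-close to a $1$-form $\alpha$ with $C^k$ norms at most $r^{-C_k}$. We claim that $\eta\in\fm$.

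Write $\|\alpha\|_{k,q}$ for the $C^k$ norm along $W^u_1(q)$ of a section of $T^*P$. The chain rule gives
\[
\|(\Psi_\ell)_*\alpha\|_{k,\Psi_\ell q}\leq C_ke^{C\ell}\vartheta^{k\ell}\|\alpha\|_{k,q}+C_{k,\ell}\|\alpha\|_{k-1,q}.
\]
For large $k$ and then large $\ell$, interpolation turns this into
\begin{equation}\label{eq:LYform}
\|(\Psi_\ell)_*\alpha\|_{k,\Psi_\ell q}\leq\tfrac12\|\alpha\|_{k,q}+C_k\|\alpha\|_{0,q}.
\end{equation}
Push $\alpha$ forward until it is defined on a unit disc, and then iterate \eqref{eq:LYform} for a time $O(\log(1/r))$. Throughout, it stays $O(r^\infty)$-close to the invariant form $\langle\eta_1,\Theta\rangle$, so it ends with bounded $C^k$ norm. In the limit, $\langle\eta,\Theta\rangle$ is $C^{k-1}$ along some unstable disc. This disc contains a point with dense forward orbit in $Q$. By \eqref{eq:LYform} again, $\langle\eta,\Theta\rangle$ is uniformly $C^{k-2}$ along all unstable leaves. The same holds along stable leaves. Along the third foliation, smoothness follows from invariance and equivariance. As $k$ is arbitrary, \eqref{eq:fourier} proves the claim.

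Write $\eta_0=\eta'+\eta''$, with $\eta'\in\fm$ and $\eta''\perp\fm$. If $|\eta''|\geq r^C$ along a subsequence, the claim applied to $\alpha=(\dd\psi-\langle\eta',\Theta\rangle)/|\eta''|$ gives a contradiction. Hence $\eta''=O(r^\infty)$ and $\eta_\infty\in\fm$.

\emph{Step 3: curvature.} Modulo the ideal $\fm^\perp$, the form $\Theta$ is smooth and has a curvature $\Omega$. Let $q'\in W^s_{cr}(q)$, and extend a unit vector $v\in\ker\Theta_{q'}$ as a constant field in a chart. At distance $\delta$ from $q'$ we have $\eta(\cdot)-\eta'=O(r^{-C}\delta+r^\infty)$ and $\Theta(v)=O(\delta^c)$. By \eqref{eq:dpsi}, the form $\alpha=\dd\psi-\langle\eta',\Theta\rangle$ satisfies $\alpha(v)=O(r^{-C}\delta^{1+c}+r^\infty)$ there. Its $C^2$ norm is at most $r^{-C}$. Taking $\delta=r^n$, with $n\to\infty$ slowly, shows that the gradient of $\alpha(v)$ at $q'$ is $O(r^\infty)$. So $\dd\alpha=O(r^\infty)$ on $\ker\Theta_{q'}$, that is, $\langle\eta',\Omega\rangle=O(r^\infty)$ on $W^s_{cr}(q)$.

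Flow backward for a time $C\log(1/r)$ and pass to the limit. The invariant form $\langle\eta_\infty,\Omega\rangle$ vanishes on a stable disc, hence on a dense orbit, hence everywhere. Let $\mathfrak a$ be the ideal annihilated by the coadjoint orbit of $\eta_\infty$. By equivariance $\Omega$ vanishes modulo $\mathfrak a$, so the smooth distribution $\Theta^{-1}(\mathfrak a)$ is integrable. The lift of a small quadrilateral stays in one of its local leaves. Therefore $\fb\subset\mathfrak a$, a contradiction.
\end{proof}

For a representation $\sigma$ with highest weight $\eta$, put $\eta_k:=\Ad_k^*\eta$. For $\xi\in\fb$, define
\begin{equation}\label{eq:seminorm}
\|\xi\|_\sigma^2:=\int_H\langle\eta_k,\xi\rangle^2\,\dd k=\langle\eta,\xi_\fz\rangle^2+\sum_j\frac{|\eta_{(j)}|^2|\xi_{(j)}|^2}{\dim\fg_j},
\end{equation}
where $(j)$ denotes the component in $\fg_j$. Set
\[
\mathsf M(I,J):=\max_{z,z'\in I\times J}\|\log h_z(z')\|_\sigma.
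\]
By \eqref{eq:corner} and \eqref{eq:seminorm}, fixing the corner $z\in I\times J$ changes this maximum by a bounded factor only.

\begin{corollary}\label{cor:nonflat}
Let $I,J$ be cells of depth at most $n$.
\begin{enumerate}[(i)]
\item If $\Lambda$ is large, then $\mathsf M(I,J)\gtrsim\Lambda e^{-Cn}$.
\item Fix an orthogonal representation $\rho$ of $H$. Let $u(x),u'(y)$ be vectors, where $u'(y)$ is a unit vector orthogonal to the $B$-invariant ones. Then
\[
\sup_{I\times J}|\rho(h(x,y))u'(y)-u(x)|\gtrsim e^{-Cn}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:nonflat} to a full product inside $I\times J$, with corner $z=(x_0,y_0)$. For (i), take $f=\langle\eta_1,\log(\cdot)\rangle$, where $\eta_1$ is the largest component of $\eta|_\fb$, normalized and extended by zero. For (ii), let $\delta$ be the supremum. By \eqref{eq:corner}, $\rho(h_z(x,y))$ moves $u'':=\rho(h(x_0,y_0))u'(y_0)$ by at most $4\delta$. Take $f(g)=\langle\rho(g)w,u''\rangle$ for a suitable bounded $w$.
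\end{proof}

\subsection{Regular cells}\label{ss:regular}

A lower bound for a maximum is not enough, since the maximum could be attained on a tiny part of the cell. We now show that this happens only at a small proportion of the scales.

Let $\mc E\to M$ be a smooth vector bundle with a smooth linear lift $\mc A_t$ of the flow. Let $\mathbb L\subset\mc E$ be an invariant H\"older line subbundle, with local unit section $\bb$. A past $y_*\in\Sigma^-_{i_*}$ determines an unstable disc $W$ crossing $R_{i_*}$, and we view $\Sigma^+_{i_*}$ as a subset of $W$.

\begin{proposition}\label{prop:regular}
Given $m_0$, there are $\theta<1$ and $C_*$ with the following property. For every $\eps>0$, there are a past $y_*$, a finite-dimensional space $V$ of functions on $W$, constants $D,c>0$, and a family of cells of $\Sigma^+_{i_*}$, called \emph{regular}, such that:
\begin{enumerate}[start=0,label=\textup{(R\arabic*)}]
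\item if $\alpha$ is a section of $\mc E^*$ on a ball of radius $r$ in $W$, then on this ball $\langle\alpha,\bb\rangle$ is within $Dr^{m_0+1}\|\alpha\|_{C^{m_0+1}}$ of an element of $V$;
\item if $I$ is regular and $I'\subset I$, then $\osc_{I'}g\leq D\theta^{|I'|-|I|}\sup_I|g|$ for $g\in V$;
\item if $I'\subset I$ are both regular, then $\sup_{I'}|g|\geq D^{-1}e^{-C_*(|I'|-|I|)}\sup_I|g|$ for $g\in V$;
\item outside a set of measure $De^{-cN}$, for every $n\geq N$ a point lies in at most $\eps n$ irregular cells of depth at most $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of the leaf.} Let $r_k$ be the least rank of a $C^k$ subbundle of $\mc E$ containing $\mathbb L$ over some nonempty open subset of some unstable leaf. This sequence is nondecreasing and bounded, so it equals some $r$ for large $k$. We take $k$ large, depending on $\eps$, with $r_{k-1}=r$. Flowing forward, we find $y_*$ and such a $C^k$ subbundle of rank $r$ over $W$. Choose a frame $e_1,\dots,e_r$ of it and write $\bb=\sum\beta_le_l$. Let $V$ consist of the functions $g=\sum P_l\beta_l$, where the $P_l$ are polynomials of degree at most $m_0$ in a chart of $W$. Taylor's formula gives (R0). Put $\e:=e_1\wedge\dots\wedge e_r$. Then
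\begin{equation}\label{eq:cramer}
g\,\e=\bb\wedge\zeta,\qquad\zeta:=\sum_l(-1)^{l-1}P_l\,e_1\wedge\dots\widehat{e_l}\dots\wedge e_r.
\end{equation}
We consider two spaces $\mc V$ of sections. One is $\R\e$, and we then put $m=0$. The other is the space of all these $\zeta$, and we then fix $m\geq\max(m_0,\dim\mc V)$ depending only on $m_0$ and $\mc E$. In both cases $j^m$ is injective on $\mc V$ at every point, and $m\geq d-1$, where $d:=\dim\mc V$.

For each cell $I$, flow for the time of $|I|$ returns of a point of $I$. The image of $I$ lies well inside an unstable disc $\D_I$ of fixed radius, and it contains a ball of radius bounded below. We identify the $\D_I$, and the bundles over them, by uniformly smooth charts. Let $\zeta_I$ be the image of $\zeta$ under the cocycle, and $\|\zeta_I\|_k$ its $C^k$ norm on $\D_I$. Call $I$ \emph{regular} if, for both spaces,
\begin{equation}\label{eq:regular}
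\|\zeta_I\|_k\leq D_1|j^m\zeta_I(p)|\qquad\text{for all }\zeta\in\mc V,\ p\in\D_I,
\end{equation}
where $D_1$ will be chosen large. Note that $m$-jets are transported by a linear cocycle whose one-step norm and inverse norm are bounded independently of $k$.

\emph{Step 2: a volume count.} Let $I'\subset I$ with $|I'|=|I|+\ell$ and $\ell$ large. The preimage of $\D_{I'}$ lies in $\D_I$, and all derivatives of the backward flow on $\D_{I'}$ are $O(\vartheta^\ell)$. For $p$ in this preimage, Taylor's formula and the chain rule give
\[
\|\zeta_{I'}\|_k\leq C_ke^{C_0\ell}\big(\vartheta^{k\ell}\|\zeta_I\|_k+|j^{k-1}\zeta_I(p)|\big),
\]
with $C_0$ independent of $k$. Call the step from $I$ to $I'$ \emph{degenerate} if $|j^{k-1}\zeta_I(p)|\leq\vartheta^{k\ell}\|\zeta_I\|_k$ for some such $p$ and some $\zeta\neq0$. Let $v_I$ be the volume of $\{\zeta\in\mc V:\|\zeta_I\|_k\leq1\}$. Once $\ell$ is large in terms of $k$, every step satisfies $v_{I'}\geq e^{-C_1\ell}v_I$, and a degenerate one satisfies $v_{I'}\geq e^{-C_1\ell}\vartheta^{-k\ell}v_I$. On the other hand $v_I\lesssim e^{C_1|I|}$, because $j^m$ is injective. Here $C_1$ is independent of $k$. So along \emph{every} branch, at most $Cn/k+O(1)$ of the first $n$ steps are degenerate, with $C$ independent of $k$. We fix $k$ with $C/k<\eps/10$, and then $\ell$.

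\emph{Step 3: lowering the order of the jet.} After a nondegenerate step, $\|\zeta_{I'}\|_k\lesssim|j^{k-1}\zeta_{I'}(p)|$ for all $\zeta\in\mc V$ and $p\in\D_{I'}$. The spaces so obtained form a precompact family of $d$-dimensional spaces of $C^{k-1}$ sections. On each limit space, $j^{k-1}$ is injective at every point.

We claim that on such a space $j^m$ is injective almost everywhere. Otherwise, since $m\geq d-1$, there is $l\in[-1,m-1]$ such that $j^l$ and $j^{l+1}$ have the same nonzero kernel, of fixed dimension, on a set $Z$ of positive measure. (By convention $j^{-1}=0$.) Near a point of $Z$, any vector of this kernel extends to a $C^1$ map $p\mapsto\zeta^p$ into the space, with $\zeta^p$ in the kernel for $p\in Z$. Differentiate $j^{l+1}\zeta^p(p)=0$ at a density point of $Z$. The components of order at most $l$ show that $\partial_p\zeta^p\in\ker j^l=\ker j^{l+1}$. The top components then show that $j^{l+2}\zeta^p(p)=0$. Iterating, $j^{k-1}$ has a kernel at almost every point of $Z$, a contradiction.

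By compactness there is $\delta>0$ such that $|j^m\zeta_{I'}(p)|\geq\delta\|\zeta_{I'}\|_k$ for all $\zeta$, outside a subset of $I'$ of conditional measure $\eps/100$. Take $\ell'$ large. If a subcell of depth $|I'|+\ell'$ is not contained in that subset, the same bound holds, with $\delta/2$, on the preimages of the discs of all its subcells. Its subcells at most $\ell$ levels deeper then satisfy \eqref{eq:regular} for a suitable $D_1$. Step 2 and \eqref{eq:azuma}, applied to both spaces, now give (R3).

\emph{Step 4: regular cells.} On $I$, the cocycle sends $\bb$ to $\mathsf m_I\bb$, where $\log|\mathsf m_I|$ has uniformly bounded H\"older seminorm on the image of $I$. By \eqref{eq:cramer},
\[
g\,\e_I=\mathsf m_I\,\bb\wedge\zeta_I.
\]
Let $I$ be regular. Then $|\e_I|\asymp\|\e_I\|_k$ on $\D_I$. So the H\"older norm of $g$ on the image of $I$ is $O(|\mathsf m_I|\,\|\zeta_I\|_k/\|\e_I\|_k)$.

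Conversely, $\sup|\bb\wedge\zeta_I|\gtrsim\|\zeta_I\|_k$ on the image of $I$. If not, normalize $\e_I,\zeta_I$ and pass to a limit. The limit of $\e_I$ defines a $C^{k-1}$ subbundle of rank $r$ containing $\mathbb L$. The limit $\zeta$ of $\zeta_I$ is a section of its $(r-1)$-th exterior power, with nowhere vanishing $m$-jet, and $\bb\wedge\zeta=0$ on a ball. On an open set where $\zeta\neq0$, it defines a $C^{k-1}$ subbundle of rank $r-1$ containing $\mathbb L$. This contradicts $r_{k-1}=r$.

These two bounds give (R1). They also show that $\sup_I|g|\asymp|\mathsf m_I|\,|j^m\zeta_I|/|\e_I|$, evaluated at any point of $I$. Along an orbit, the right side changes by a factor at most $e^{C_*}$ per step, with $C_*$ independent of $k$. This gives (R2).
\end{proof}

\subsection{Polynomial approximation}

\begin{lemma}\label{lem:approx}
Given $\delta_0\in(0,1/2)$, there are $\theta<1$ and $C_*$ such that for every $\eps>0$ there are $D,c>0$ with the following property. Let $N$ be large and $n_1:=\lfloor\delta_0N\rfloor$. To each pair $I_1,J_1$ of cells of depth $n_1$, one can attach finite-dimensional spaces $V^+,V^-$ of functions on $I_1,J_1$, families of regular subcells, and subsets $I_1'\subset I_1$, $J_1'\subset J_1$, such that:
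\begin{enumerate}[(i)]
\item $V^\pm$ contain the constants and satisfy \textup{(R1)} and \textup{(R2)}, both as stated and with $\sup$ replaced by $\osc$;
\item for $n\geq N$, a point of $I_1'$ or $J_1'$ lies in at most $\eps n$ irregular cells of depth in $[n_1,n]$, and the union of the sets $I_1'\times J_1'$ has measure at least $1-De^{-cN}$;
\item for $z\in I_1\times J_1$ and $f$ in a bounded subset of $C^\infty(G)$, the function $f\circ h_z$ on $I_1\times J_1$ is within $O(e^{-2N})$ of $V^+\otimes V^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_0:=\lfloor n_1/C_2\rfloor$, where $C_2$ is large and depends only on the flow. Let $I_0\supset I_1$ and $J_0\supset J_1$ have depth $n_0$. Fix for now $z_*=(x^*,y^*)\in I_0\times J_0$, and put $q_*:=\sfs(z_*)$. For $x\in I_0$, let $\mathbf j(x)$ consist of the corresponding point of $W^u(q_*)$ and the $m_1$-jet of the stable leaf through that point. Define $\mathbf j'(y)$ symmetrically.

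The element $h_{q_*}(x,y)$ is found by intersecting these two leaves after moving one of them by the flow and by $G$. This intersection is transverse. Replacing the leaves by their Taylor polynomials, we see that $h_{q_*}(x,y)$ is a uniformly smooth function of $(\mathbf j(x),\mathbf j'(y))$, up to an error $O(\vartheta^{m_1n_0})$. We choose $m_1$, depending on $\delta_0$, so that this is $O(e^{-3N})$. By \eqref{eq:corner}, the same holds for $f\circ h_z$. Jets are H\"older, so $\mathbf j$ and $\mathbf j'$ vary by $O(e^{-cN})$ on $I_0$ and $J_0$. By Taylor's formula, $f\circ h_z$ is within $O(e^{-3N})$ of a polynomial in $(\mathbf j,\mathbf j')$ with bounded coefficients and some fixed degree $m_2$.

For $q\in P$, let $\mc J_q$ be the space of distributions of order at most $m_1$ supported at $q$. The distributions carried by $W^s(q)$ form a subspace of fixed dimension $d_1$. Its Pl\"ucker line defines an invariant H\"older line $\mathbb L$ in $\mc E:=\Sym^{m_2}\wedge^{d_1}\mc J$, and both descend to $M$. The Taylor coefficients of a graph are ratios of Pl\"ucker coordinates with a common denominator. Hence each monomial in $\mathbf j$ of degree at most $m_2$ equals $\langle\alpha,\bb\rangle/\langle\alpha_0,\bb\rangle$. Here $\alpha,\alpha_0$ are uniformly smooth sections of $\mc E^*$ along $W^u(z_*)$, and $|\langle\alpha_0,\bb\rangle|\asymp1$.

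Apply Proposition \ref{prop:regular} to $\mc E$, with $m_0$ to be chosen. Take for $y^*$ the past $y_*$, followed by a connecting word of fixed length, followed by the word $J_0$. Flowing backward for $n_0+O(1)$ returns sends $I_1$ into a ball of radius $O(\vartheta^{n_1})$ in $W$. The pullbacks of $\alpha,\alpha_0$ are defined on an $e^{-Cn_0}$-neighborhood of it. Their derivatives of order $l$ are $O(e^{C_{\mc E}n_0+Cln_0})$, where $C$ depends only on the flow. The pulled back denominator has size at least $e^{-C_{\mc E}n_0}$ and varies by a bounded factor. Choose $C_2$ so that $e^{Cn_0}\vartheta^{n_1}\leq e^{-n_0}$, and then $m_0$ large. By (R0), each monomial is within $O(e^{-3N})$ of $g/g_0$ on $I_1$. Here $g,g_0\in V$, and $g_0$ is a fixed function which varies by a bounded factor on $I_1$.

Put $V^+:=V/g_0$, and transport the regular cells. Properties (R1) and (R2) persist with a larger $D$, and their $\osc$ versions follow by subtracting a constant. Let $I_1'$ be the set of $x\in I_1$ whose image in $W$ is not exceptional in (R3). Summing over $J_0$, bounded distortion shows that the pairs $(x,y)$ so removed have measure $O(e^{-cN})$. Reversing time gives $x^*$, $V^-$ and $J_1'$.
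\end{proof}

\subsection{Scalar phases}\label{ss:scalar}

For a real function $\phi\in V^+\otimes V^-$, put
\[
\Delta(x,x';y,y'):=\phi(x,y)-\phi(x',y)-\phi(x,y')+\phi(x',y').
\]
Let $\Delta(I,J)$ be the maximum of $|\Delta|$ over $x,x'\in I$ and $y,y'\in J$. It obeys (R1) and (R2) in each of $I$ and $J$.

\begin{lemma}\label{lem:scalar}
Fix $\delta,C_3>0$, and let $\eps$ in Lemma \ref{lem:approx} be small enough in terms of $\delta,C_3,\theta,C_*$. Let $I^0,J^0$ be regular cells of depth at most $C_3N$, with $e^{\delta N}\leq\Delta(I^0,J^0)\leq e^N$. Then the kernel $\mathbf 1_{I_1'\times J_1'}e^{i\phi}$ has norm $O(e^{-cN})$ from $L^2(J^0)$ to $L^2(I^0)$, for the normalized measures.
\end{lemma}

\begin{proof}
All cells below have depth $O(N)$. So a point of $I_1'$ or $J_1'$ lies in at most $\eps'N$ irregular ones, where $\eps'=C\eps$. Fix a large integer $n_*\geq\log D$, and put $A:=(C_*+1)n_*$ and $\ell:=C_4n_*$. We choose the integer $C_4$, depending only on $\theta$ and $C_*$, so that $D\theta^\ell\leq e^{-2A}$.

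We build a tree of cells with root $J^0$. The successors of a regular node are its subcells $\ell$ levels deeper. Those of an irregular node are its subcells one level deeper. We stop on reaching depth $|J^0|+n_2$, where $n_2:=\delta N/(4C_*)$.

\emph{Step 1: majorants.} Let $g\in L^2(J^0)$ be supported in $J_1'$. Mark a point $y_J$ in each node $J$, and let $F_J(x)$ be the average over $y\in J$ of $e^{i(\phi(x,y)-\phi(x,y_J))}g(y)$. Define a pseudometric on $I^0$ by
\[
d_J(x,x'):=\sup_{J'\subset J}\theta^{|J|-|J'|}\max_{y,y'\in J'}|\Delta(x,x';y,y')|.
\]
We have $F_J=\sum p_{J'}e^{i\phi_{J'}}F_{J'}$, summed over the successors $J'$ with their conditional probabilities. Here $\phi_{J'}:=\phi(\cdot,y_{J'})-\phi(\cdot,y_J)$ is $1$-Lipschitz for $d_J$, and $d_{J'}\leq\theta d_J$. With $A_0:=2/(1-\theta)$, we construct functions $u_J\geq|F_J|$ such that
\begin{equation}\label{eq:cone}
u_J(x')\leq e^{d_J(x,x')}u_J(x),\qquad|F_J(x)-F_J(x')|\leq A_0(e^{d_J(x,x')}-1)u_J(x).
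\end{equation}
At a terminal node, take the constant $u_J=\|g\|_{L^2(J)}$. At any other node, put $\tilde u_J:=(\sum p_{J'}u_{J'}^2)^{1/2}$. Then $|F_J|\leq\tilde u_J$, and \eqref{eq:cone} holds for $\tilde u_J$, with $\theta d_J$ in the first inequality and $1+\theta A_0<A_0$ in the second. For a small $b_1>0$ chosen in Step 2, set
\[
Z_J:=\{|F_J|\leq(1-b_1)\tilde u_J\},\qquad\chi_J:=1-b\big(1-d_J(\cdot,Z_J)/r_0\big)_+,\qquad u_J:=\chi_J\tilde u_J.
\]
If $r_0$ is small, then $|F_J|\leq(1-b_1/2)\tilde u_J$ within distance $r_0$ of $Z_J$. If then $b$ is small, $u_J$ majorizes $|F_J|$ and satisfies \eqref{eq:cone}. Unwinding the induction,
\begin{equation}\label{eq:product}
|F_{J^0}(x)|^2\leq\int_{J^0}|g(y)|^2\prod_{J\ni y}\chi_J(x)^2\,\dd y,
\end{equation}
where the product runs over the nonterminal nodes.

\emph{Step 2: cancellation.} Let $J$ be a regular nonterminal node and $I$ a regular cell. We say that they are \emph{matched} if $e^{-A}\leq\Delta(I,J)\leq1$. We claim that $I$ then meets $Z_J$. At a point outside $Z_J$,
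\[
\sum p_{J'}\big(|e^{i\phi_{J'}}F_{J'}-F_J|^2+u_{J'}^2-|F_{J'}|^2\big)=\tilde u_J^2-|F_J|^2\leq2b_1\tilde u_J^2.
\]
For $b_1$ small in terms of $\ell$, the numbers $e^{i\phi_{J'}}F_{J'}$ thus have the same argument up to $e^{-2A}$, and $u_{J'}\leq2|F_{J'}|$. By (R1), $d_J\leq D$ on $I$, so $d_{J'}\leq e^{-2A}$ on $I$. If $I$ missed $Z_J$, then by \eqref{eq:cone} the argument of each $F_{J'}$ would vary by $O(e^{-2A})$ on $I$. Every $\Delta(x,x';y,y')$ on $I\times J$ would then be $O(e^{-2A})$ modulo $2\pi$. This is impossible for large $n_*$, and the claim follows. By (R1) in $x$, there is a fixed $\ell'$ such that $\chi_J\leq1-b/2$ on some subcell of $I$ of depth $|I|+\ell'$.

\emph{Step 3: counting.} Fix $x\in I^0\cap I_1'$ and $y\in J^0\cap J_1'$. At least $n_2/(2\ell)$ regular nonterminal nodes $J$ contain $y$. Each satisfies $\Delta(I^0,J)>1$, by (R2). Let $I\ni x$ be the first regular cell with $\Delta(I,J)\leq1$, let $I^-$ be the preceding regular cell, and put $n:=|I|-|I^-|$. If $n\leq n_*$, then $I$ and $J$ are matched, by (R2). If $n>n_*$, then
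\[
0<\log\Delta(I^-,J)\leq(C_*+1)n.
\]
This quantity drops by at least $2A$ from one regular node $J$ to the next. So a given gap of length $n>n_*$ accounts for at most $2n/n_*$ nodes. The lengths of all these gaps add up to at most $2\eps'N$. They therefore account for at most $4C_4\eps'N/\ell$ nodes, which is less than $n_2/(4\ell)$ if $\eps$ is small. Hence at least $n_2/(4\ell)$ nodes are matched.

By (R1), a cell $I$ is matched with at most one node containing $y$, and a node is matched with at most $\ell$ cells containing $x$. For fixed $y$, apply Step 2 and \eqref{eq:azuma} in the variable $x$. Outside a set of measure $O(e^{-cN})$, each $x\in I^0\cap I_1'$ has $\chi_J(x)\leq1-b/2$ for at least $cN$ nodes $J\ni y$. Integrating \eqref{eq:product} in $x$ finishes the proof.
\end{proof}

\subsection{Non-abelian phases}\label{ss:nonabelian}

Let $U:=\R\oplus(\fb\cap[\fg,\fg])$, of dimension $d+1$, and let $\rho$ be the representation of $H$ on $\Sym^2U$. We fix $\delta_0$ so small that the factors $e^{-Cn}$ in Corollary \ref{cor:nonflat}, for this $\rho$, are at least $e^{-N/4}$ when $n\leq2\delta_0N$.

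\begin{lemma}\label{lem:escape}
Let $g_1,\dots,g_d$ be independent random elements of $B$, each of the form $b(y)h(x,y)^{-1}a(x)$, where $(x,y)$ has law $\mu^+\otimes\mu^-$ and $a,b$ are arbitrary measurable $B$-valued functions. For all $k\in H$, $s>0$ and $\xi\in\fb$ with $\|\xi\|_\sigma\neq0$,
\[
\mathbb P\big(|\langle\eta_{g_d\cdots g_1k},\xi\rangle|\leq s\|\xi\|_\sigma\big)\leq Cs^c.
\]
\end{lemma}

\begin{proof}
We first show that for measurable $u,u'$ as in Corollary \ref{cor:nonflat}(ii),
\begin{equation}\label{eq:remez}
\mathbb P\big(|\rho(h(x,y))u'(y)-u(x)|\leq e^{-N}\big)\lesssim e^{-cN}.
\end{equation}
Use Lemma \ref{lem:approx} with $\eps<\delta_0/10$. Let $\nu$ be the relative measure in $I_1\times J_1$ of the part of the event which lies in $I_1'\times J_1'$. By Cauchy--Schwarz in each variable, there is a corner $z$ such that all four vertices of the quadrilateral from $z$ to $(x,y)$ lie in this part, for a set of $(x,y)$ of relative measure at least $\nu^4$. On this set, as in Corollary \ref{cor:nonflat}, $f:=\rho(h_z)u''-u''$ satisfies $|f|\leq4e^{-N}$. By that corollary and \eqref{eq:corner}, $\max|f|\gtrsim e^{-N/4}$ on every pair of subcells of depth at most $2n_1$. If both subcells are regular, Lemma \ref{lem:approx} gives a pair, a fixed number of levels deeper, on which $|f|>4e^{-N}$. A point of $I_1'\times J_1'$ lies in at least $n_1/2$ regular pairs of equal depth in $[n_1,2n_1]$. So $\nu^4\lesssim e^{-cN}$ by \eqref{eq:azuma}, which proves \eqref{eq:remez}.

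The summands $\R$ and $\fg_j$ of $U$ are absolutely irreducible and pairwise inequivalent under $B$. Let $u\in U$ have a unit component in each. We show by induction on $l\leq d$ that for every subspace $U_1$ of dimension $l$,
\begin{equation}\label{eq:subspace}
\mathbb P\big(\dist(g_l\cdots g_1u,U_1)\leq s\big)\leq Cs^c.
\end{equation}
Every vector of $Bu$ is at distance at least $1$ from every proper invariant subspace. This settles the case $l=0$, and the case where $U_1$ is close to an invariant subspace. Otherwise, the orthogonal projector onto $U_1$ has a component of norm at least $c$ orthogonal to the $B$-invariant part of $\Sym^2U$.

Let $g,g'$ be independent copies of $g_l$, and $v:=g_{l-1}\cdots g_1u$. By Cauchy--Schwarz, the square of the probability in \eqref{eq:subspace} is at most the probability that $v$ is $s$-close to both $g^{-1}U_1$ and $g'^{-1}U_1$. By \eqref{eq:remez}, outside an event of probability $Cs^c$, the largest principal angle between these spaces is at least $s^{1/2}$. Then $v$ is $O(s^{1/2})$-close to a subspace of dimension $l-1$ which depends only on $g,g'$. The induction hypothesis gives \eqref{eq:subspace}.

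Finally, take $u=(1,(\Ad_k\eta_{(j)}/|\eta_{(j)}|)_j)$, with any unit vector in place of a zero component. The quantity in the lemma is the scalar product of $g_d\cdots g_1u$ with $(\langle\eta,\xi_\fz\rangle,(|\eta_{(j)}|\xi_{(j)})_j)$. This vector has norm comparable to $\|\xi\|_\sigma$. Apply \eqref{eq:subspace} to its orthogonal hyperplane.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $N:=\log\Lambda$ be large. Choose $\delta\in(0,1/4)$ so small that $|\log h_z|\lesssim e^{-2\delta N}$ on any pair of cells of depth $n_1$ containing $z$. Then apply Lemma \ref{lem:approx} with $\eps$ small.

\emph{Step 1: choosing the cells.} For $(x,y)\in I_1'\times J_1'$, let $J$ be the first regular cell containing $y$. Let $I$ be the first regular cell containing $x$ with $\mathsf M(I,J)\leq e^{\delta N}$. Since $\mathsf M(I,J)\lesssim\Lambda\theta_0^{|I|}$, its depth is $O(N)$. The products $I\times J$ so obtained are disjoint. By Corollary \ref{cor:nonflat}(i), $I$ is not the first regular cell containing $x$. The preceding regular cell $I^-$ has $|I|-|I^-|=O(\eps N)$ and $\mathsf M(I^-,J)>e^{\delta N}$. Apply (R2), through Lemma \ref{lem:approx}(iii), to the linear components of $\log h_z$, with $z\in I\times J$. For small $\eps$ we get
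\[
e^{\delta N/2}\leq\mathsf M(I,J)\leq e^{\delta N}.
\]
Fix $z,z'\in I\times J$ realizing $\mathsf M(I,J)$, and put $\xi_*:=\log h_z(z')$.

\emph{Step 2: passing to scalar phases.} Let $v_0$ be a unit highest weight vector. By Schur orthogonality, $\sfW v(k):=\sqrt{\dim\pi}\,\langle v,\pi(k)v_0\rangle$ defines an isometry into $L^2(H)$, and $|\sfW\sigma(g)v|$ is the left translate of $|\sfW v|$ by the $H$-component of $g$. For $\xi\in\fb$, the vector $\dd\sigma(\xi)v_0-i\langle\eta,\xi\rangle v_0$ is a combination of the vectors obtained by applying negative root vectors to $v_0$. For a root of $\fg_j$, such a vector has norm $O(|\eta_{(j)}|^{1/2})$. Schur orthogonality and Duhamel's formula therefore give
\begin{equation}\label{eq:coherent}
\big\|\sfW\sigma(\exp\xi)-e^{i\langle\eta_k,\xi\rangle}\sfW\big\|\lesssim\sum_j|\eta_{(j)}|^{1/2}|\xi_{(j)}|\lesssim\big(\|\xi\|_\sigma|\xi|\big)^{1/2}.
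\end{equation}
For $\xi=\log h_z(x,y)$ on $I\times J$, this is $O(e^{-\delta N/2})$.

By \eqref{eq:corner}, $h=a(x)h_zb(y)$ on $I\times J$, with $a,b$ valued in $B$. Absorb $a$ and $b$ into the test functions and apply \eqref{eq:coherent}. For each $k\in H$ we are left with the phase $\langle\eta_k,\log h_z\rangle$. It is within $O(e^{-N})$ of $V^+\otimes V^-$, and one of its mixed differences is $\langle\eta_k,\xi_*\rangle$. So Lemma \ref{lem:scalar}, with $\delta/5$ for $\delta$, applies unless $|\langle\eta_k,\xi_*\rangle|\leq e^{\delta N/4}$. For such $k$ we use the trivial bound.

Put $\xi(x,y):=\Ad_{b(y)}^{-1}\xi_*$ on $I\times J$. Let $\mc B$ be the set of $(x,y,k)$ such that $(x,y)$ lies in one of the chosen products and
\[
|\langle\eta_k,\xi(x,y)\rangle|\leq e^{-\delta N/4}\|\xi(x,y)\|_\sigma.
\]
We sum over the disjoint products by Cauchy--Schwarz. The complement of $\bigcup I_1'\times J_1'$ is handled by Cauchy--Schwarz and its small measure. This gives
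\begin{equation}\label{eq:bad}
\|\mc Kg\|^2\lesssim e^{-cN}\|g\|^2+\int_{\mc B}|\sfW g(y)(k)|^2\,\dd\mu^+(x)\,\dd\mu^-(y)\,\dd k.
\end{equation}

\emph{Step 3: avoiding $\mc B$.} Apply \eqref{eq:bad} to $g=(\mc K^*\mc K)^{2d}g_0$. Let $x,x_1,y_1,\dots,x_{2d},y_{2d}$ be independent, with laws $\mu^\pm$, and put $k_l:=h(x_l,y_l)^{-1}h(x_l,y_{l-1})k_{l-1}$, keeping only the $H$-components. By Jensen's inequality, the integral in \eqref{eq:bad} is at most
\[
\|g_0\|^2\sup_{y_0,k_0}\mathbb P\big((x,y_{2d},k_{2d})\in\mc B\big).
\]
Condition on $x$ and on the pairs $(x_l,y_l)$ with $l$ even. Then $k_{2d}=g_d\cdots g_1k_0$, with independent factors of the form allowed in Lemma \ref{lem:escape}. So this probability is $O(e^{-cN})$. Hence $\|\mc K\|^{4d+1}=\|\mc K(\mc K^*\mc K)^{2d}\|\lesssim e^{-cN}$.
\end{proof}

\section{Proof of the Theorem}

\subsection{The resolvent}

Let $L_0f(x)=\sum_{Tx'=x}\mathsf p(x')f(x')$ be the normalized transfer operator of $\mu$. Write $t(g)$ for the $\R$-component of $g\in G$, so that $t(\mathsf c_n)$ is the $n$-th return time up to a bounded error. For $a\in\R$, define
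\[
Lf=L_{\sigma,a}f:=L_0\big(e^{-at(\mathsf c)}\sigma(\mathsf c)f\big)
\]
on Lipschitz functions of $x$, with the norm $\|f\|=\|f\|_\infty+\Lip f$. The Lipschitz constant is taken within each $\Sigma_i^+$. By \eqref{eq:lipc}, for bounded $a$,
\begin{equation}\label{eq:LY}
\|L^nf\|_\infty\lesssim e^{C|a|n}\|f\|_\infty,\qquad\Lip(L^nf)\lesssim e^{C|a|n}\big(\theta_0^n\Lip f+(1+\Lambda)\|f\|_\infty\big).
\end{equation}
For $a>0$ the spectral radius of $L$ is less than $1$.

\begin{proposition}\label{prop:resolvent}
If $\kappa=\kappa(\sigma)>0$ and $|a|\leq c\min(1,\kappa^2)$, then $1-L$ is invertible and $\|(1-L)^{-1}\|\lesssim(1+\Lambda)^2+\kappa^{-2}$.
\end{proposition}

\begin{proof}
\emph{Large $\Lambda$.} Normalize $\|f\|_\infty+\Lambda^{-1}\Lip f=1$, and let $n=\lceil C_5\log\Lambda\rceil$ with $C_5$ large. Write $L^nf(x)$ as an integral over the past, and use \eqref{eq:factor}. Up to an error $O(e^{C|a|n}\Lambda\theta_0^n)$, it equals
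\[
\int\mathsf r(x,y)\sigma(h(x,y))g(y)\,\dd\mu^-(y),
\]
where $\mathsf r$ is scalar and uniformly Lipschitz, and $|g|\lesssim e^{C|a|n}$. Replace $\mathsf r$ by a function constant on pairs of cells of depth $\delta\log\Lambda$. The error is $O(\Lambda^{-c\delta})$, and there are $O(\Lambda^{C\delta})$ pairs. For small $\delta$ and then small $|a|$, Proposition \ref{prop:main} gives $\|L^nf\|_{L^2}\lesssim\Lambda^{-c}$. The spectral gap of $L_0$ and \eqref{eq:LY} give
\[
\|L^{2n}f\|_\infty^2\lesssim e^{C|a|n}\big\|L_0^n|L^nf|^2\big\|_\infty\lesssim\Lambda^{-c}.
\]
By \eqref{eq:LY} again, $L^{3n}$ has norm at most $1/2$ for the weighted norm, provided $\Lambda\geq\Lambda_0$ and $|a|\leq c$. The Neumann series gives the bound.

\emph{Bounded $\Lambda$.} Now $\Lambda\leq\Lambda_0$, and $\kappa$ is bounded. It suffices to prove $\|f\|_\infty\lesssim\kappa^{-2}\|(1-L)f\|$ for $a=0$. Indeed, \eqref{eq:LY} then gives the same bound for $\|f\|$. This bound persists for $|a|\leq c\kappa^2$, since $\|L_{\sigma,a}-L_{\sigma,0}\|\lesssim|a|$. Invertibility propagates from $a>0$ by continuity.

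Suppose that along a sequence of pairs $(\sigma,f)$ we have $\|f\|_\infty=1$ and $\|(1-L)f\|=o(\kappa^2)$. Put $\mathsf e:=\sigma(\mathsf c)f-f\circ T$. From $\|\sigma(\mathsf c)f-(Lf)\circ T\|_{L^2}^2=\|f\|_{L^2}^2-\|Lf\|_{L^2}^2$ we get $\|\mathsf e\|_{L^2}=o(\kappa)$. Using \eqref{eq:lipc} and $L_01=1$, we also have, for every $n$,
\[
\Lip(Lf)\leq\theta_0\Lip f+C\Lambda+C\|\mathsf e\|_\infty,\qquad\|\mathsf e\|_\infty\leq C_n\|\mathsf e\|_{L^2}+C\theta_0^n(\Lip f+\Lambda).
\]
As $\Lambda\leq\kappa$, it follows that $\Lip f\lesssim\kappa$ and $\|\mathsf e\|_\infty=o(\kappa)$. In particular $|f|\to1$ uniformly, because the preimages of a maximum point are dense.

Call a point of $M$ \emph{generic} if its forward and backward orbits are dense. Such a point has a unique coding. Over generic points, define
\[
u(\Psi_s\sfs(\omega)g):=\sigma(g)^{-1}f(\omega),\qquad0\leq s<\tau(\omega).
\]
This function changes by $o(\kappa)$ along a fixed piece of orbit. Two generic points on a stable leaf eventually have the same symbolic future, so $u$ changes by $o(\kappa)$ along the lift of the arc between them. Two generic points on an unstable leaf have the same remote past. Flowing back $n$ further steps shows that $u$ changes along the arc by $o(\kappa)+O(\theta_0^n\kappa)$ for every $n$, hence by $o(\kappa)$. We may move the base point along an admissible path to a generic point; let $v$ be the value of $u$ there. Then $|v|\to1$, and
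\[
|\sigma(\gamma)v-v|=o(\kappa)
\]
for the holonomy $\gamma$ of any fixed admissible loop with generic vertices.

By the local product structure, such loops approximate all admissible loops. So, by Lemma \ref{lem:hol}, their holonomies include an element of each coset $\gamma_jB$. They also include elements $\exp\xi_l'$, where $(\xi_l')$ is a basis of $\fb$ and $|\xi_l'|\leq1/\Lambda_0$. To see this, conjugate small quadrilaterals by admissible paths, whose endpoints are dense in $Q$. As $\|\dd\sigma(\xi'_l)\|\leq1$, we have $|\dd\sigma(\xi_l')v|\leq2|\sigma(\exp\xi_l')v-v|$. Hence $\Lambda=o(\kappa)$, and then $|\sigma(\gamma_j)v-v|=o(\kappa)$ for all $j$. This contradicts the definition of $\kappa$.
\end{proof}

\subsection{Upper bounds for correlations}

Let $f,g$ be smooth $K$-invariant functions on $Q$ of mean zero. By the Peter--Weyl theorem, their correlation is a sum of correlations of equivariant vector-valued functions $\mathsf f,\mathsf g$, with $\mathsf f(qk)=\pi(k)^{-1}\mathsf f(q)$. Only those $\pi$ which have a $K$-fixed vector occur. Polynomial factors in the highest weight of $\pi$ are absorbed by derivatives of $f$ and $g$. Let $\mc R(z)$ be the Laplace transform of the correlation of $\mathsf f$ and $\mathsf g$, where $z=a+i\lambda$, and let $\sigma=e^{i\lambda\cdot}\pi$.

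Extend $\mathsf f,\mathsf g$ to $P$ as $e^{-zs}\mathsf f(q)$ and $e^{\overline zs}\mathsf g(q)$. Let $\mathsf f_z(\omega),\mathsf g_z(\omega)$ be their integrals along $\Psi_u\sfs(\omega)$, $0\leq u\leq\tau(\omega)$. Put $\mc U\mathsf f_z:=e^{-zt(\mathsf c)}\pi(\mathsf c)^{-1}\mathsf f_z\circ T$. On functions of the future, the adjoint of $\mc U$ is $L_{\sigma,a}$. Cutting orbits at their returns shows that, for $a>0$,
\[
\mc R(z)\int\tau\,\dd\mu=\sum_{n\geq0}\langle\mc U^n\mathsf f_z,\mathsf g_z\rangle,
\]
up to an entire function which is bounded in vertical strips. Write $\mathsf f_z=\sum_{l\geq0}\mathsf f^{(l)}$ as a sum of martingale differences, where $\mathsf f^{(l)}$ depends only on $(\omega_j)_{j\geq-l}$ and $\|\mathsf f^{(l)}\|_\infty\lesssim\theta_0^l\|\mathsf f\|_{C^1}$. Let $\mathsf g_z^+$ be the conditional expectation of $\mathsf g_z$ on the future. Its Lipschitz norm is $O(\|\mathsf g\|_{C^1})$. Separating the terms with $n<l$, we obtain
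\begin{equation}\label{eq:laplace}
\mc R(z)\int\tau\,\dd\mu=\Big\langle\sum_l\mc U^l\mathsf f^{(l)},(1-L_{\sigma,a})^{-1}\mathsf g_z^+\Big\rangle+\mc R_0(z),
\end{equation}
where $\mc R_0$ is holomorphic and $O(\|\mathsf f\|_{C^1}\|\mathsf g\|_{C^1})$ for $|a|\leq c$. Proposition \ref{prop:resolvent} thus continues $\mc R$ holomorphically to $|a|<c\min(1,\kappa(\sigma)^2)$.

For trivial $\pi$, the function $\mc R$ is also holomorphic near $z=0$, with bounds by $C^k$ norms. Indeed, the resolvent of the base flow continues meromorphically \cite{FS11}. By ergodicity its polar part at $0$ is given by the projection onto constants, see \cite[\S2.2]{Lef23}.

\begin{proposition}\label{prop:upper}
Assume that $\kappa(\sigma)>0$ for every nontrivial $\sigma$ with a $K$-fixed vector. Then $Y$ is mixing. Assume moreover that these satisfy $\kappa(\sigma)^2\geq w(|\sigma|)$ when $|\sigma|\geq1$, where $w\leq1$ is nonincreasing and $w(R)\gtrsim R^{-A}$. Then for each $n$ there is $k$ such that
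\[
|C_t(f,g)|\leq C_n\big(e^{-cw(2R)t}+R^{-n}\big)\|f\|_{C^k}\|g\|_{C^k},\qquad t,R\geq1.
\]
\end{proposition}

\begin{proof}
The function $\mc R$ is locally bounded up to the imaginary axis. So the spectral measure of each $\mathsf f$ is absolutely continuous, and mixing follows from the Riemann--Lebesgue lemma and density.

For the estimate, let $\mc R_m$ be defined like $\mc R$, with $\mathsf f$ replaced by $(1+X)^m\mathsf f$, where $X$ generates the flow. Then $\mc R-(1+z)^{-m}\mc R_m$ is the Laplace transform of $e^{-t}$ times a polynomial with coefficients $O(\|\mathsf f\|_{C^m}\|\mathsf g\|_\infty)$. Let $\pi$ have highest weight of norm at most $R$. We invert $(1+z)^{-m}\mc R_m$ along the contour which follows $a=-cw(2R)$ for $|\lambda|\leq R$ and $a=0$ for $|\lambda|\geq R$, with two horizontal segments. This is allowed by \eqref{eq:laplace} and Proposition \ref{prop:resolvent}. Note that $\kappa$ is bounded below on $\{|\sigma|\leq1\}$ away from the trivial representation, by continuity. On the contour, $\mc R_m$ grows at most polynomially in $|\sigma|$, with a degree independent of $m$. For large $m$ we get the stated bound for this component. We then sum over $\pi$. The components of highest weight larger than $R$ contribute $O(R^{-n})$, by smoothness of $f$ and $g$.
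\end{proof}

\subsection{Lower bounds for correlations}\label{ss:slow}

Here $Y=Q/K$ refers to the original, possibly disconnected, groups.

\begin{lemma}\label{lem:slow}
There is $c>0$ with the following property. For each $\chi\in\mc X$ with $|\chi|\geq1$ and $\kappa(\chi)\leq c$, there is $f\in C^\infty(Y)$ with $\|f\|_{C^k}\leq C_k|\chi|^{C_k}$ for all $k$, and $|C_t(f,f)|\geq c$ for $0\leq t\leq c/\kappa(\chi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:lipc}, and since $\mathsf c\in\Gamma$, we have $|\chi(\mathsf c)-1|\lesssim\kappa(\chi)$. Define a function almost everywhere on $P$ by $\Psi_s\sfs(\omega)g\mapsto\chi(g)^{-1}$, for $0\leq s<\tau(\omega)$. It has the form $e^{-i\lambda s}u(q)$, where $\lambda$ is the time frequency of $\chi$. The function $u$ is $K_0$-invariant, has modulus one, and satisfies
\[
|u\circ\Phi_t-e^{i\lambda t}u|\lesssim(1+t)\kappa(\chi).
\]
Let $n:=|K/K_0|$. By Newton's identities, the first $n$ power sums of $n$ unit complex numbers cannot all be small. So for some $1\leq j\leq n$, the $K$-invariant function $f_0:=\sum_{k\in K/K_0}u(\cdot\,k)^j$ has $L^2$ norm bounded below. It satisfies the same inequality with $j\lambda$ for $\lambda$. Its mean is zero if $\chi|_{H_0}\neq1$. Otherwise $|\lambda|\geq1$, and taking $t=\pi/|j\lambda|$ shows that its mean is $O(\kappa(\chi))$. Hence $|C_t(f_0,f_0)|\geq c$ for $t\leq c/\kappa(\chi)$.

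In the interior of each flow box, $u$ is H\"older with constant $O(|\chi|)$, and the boundaries of the boxes have measure zero. Fixed cutoffs, mollification at scale $c|\chi|^{-C}$ and averaging over $K$ give a function $f$ as close to $f_0$ in $L^2$ as required.
\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of the Theorem]
The one-dimensional representations with a $K_0$-fixed vector are the elements of $\mc X$. Those of higher dimension are controlled by Lemma \ref{lem:varju}. Note also that $\kappa(\chi^j)\leq j\kappa(\chi)$ and $|\chi^j|=j|\chi|$. So if $\kappa$ vanishes at some $\chi\neq1$, it vanishes at some $\chi$ with $|\chi|\geq1$.

(a) follows from Proposition \ref{prop:upper} and Lemma \ref{lem:slow}.

(b) Under \eqref{eq:dioph}, apply Proposition \ref{prop:upper} with $w(R)=cR^{-2A}$ and $R=t^{1/(4A)}$. This gives rapid mixing. Conversely, the rate $t^{-\beta}$ and Lemma \ref{lem:slow} give $\kappa(\chi)^\beta\gtrsim|\chi|^{-2C_k}$, which is \eqref{eq:dioph}.

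(c) The differential of $\chi\in\mc X$ vanishes on $\fk+[\fg,\fg]$. So \eqref{eq:span} implies $\kappa(\chi)\gtrsim|\chi|$. Apply Proposition \ref{prop:upper} with $w(R)=c\log^{-2}(2+R)$ and $R=\exp(t^{1/3})$.

If \eqref{eq:span} fails, let $\zeta\in\fg^*$ vanish on $\fb+\fk+[\fg,\fg]$ and have a large norm. The differentials of the elements of $\mc X$ are cocompact in the annihilator of $\fk+[\fg,\fg]$. So we can choose $\chi_j\in\mc X$ with $\dd\chi_j=ij\zeta+O(1)$, for $0\leq j\leq R$. The vectors $(\dd\chi_j-ij\zeta,\chi_j(\gamma_1),\dots,\chi_j(\gamma_p))$ lie in a fixed bounded set, so two of them are $O(R^{-c})$-close. The quotient $\chi$ of the two characters satisfies $1\leq|\chi|\lesssim R$ and $\kappa(\chi)\lesssim R^{-c}$. By Lemma \ref{lem:slow}, the rate $t^{-\beta}$ on $C^k$ forces $c\beta\leq2C_k$.

(d) Here we may take $w$ constant in Proposition \ref{prop:upper}, and let $R\to\infty$.
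\end{proof}

\subsection{The case of flat bundles}\label{ss:flat}

We finish by identifying what separates (d) from an unconditional statement. Assertion (i) below is the spectral gap conjecture, see \cite{BG12,BdS16,Var13}.

\begin{corollary}
The following are equivalent:
\begin{enumerate}[(i)]
\item every finitely generated dense subgroup of a compact connected semisimple Lie group with trivial center has a spectral gap;
\item for every isometric extension, an ergodic component mixes at an exponential rate if and only if it satisfies \eqref{eq:span}.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (c) and (d) show that (i) implies (ii). Conversely, take a finitely generated dense subgroup without spectral gap in such a group $S$. It is the image of the fundamental group of a closed hyperbolic surface of large genus. Lift the geodesic flow to the associated flat $S$-bundle over the unit tangent bundle. Then $H=S$, $K$ is trivial and $\fb=0\oplus\R$, so \eqref{eq:span} holds.

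By a partition of unity, almost invariant vectors give functions on the flat bundle over the surface, with zero fiberwise mean, whose horizontal Rayleigh quotients tend to zero. The horizontal Laplacian is elliptic on each isotypic component. It therefore has smooth eigenfunctions $f$ of mean zero, with eigenvalues $s(1-s)$ and $s\to1$. The average of $f$ over hyperbolic circles of radius $t$ is $f$ times the spherical function of parameter $s$. Hence $C_t(f,f)\geq c_se^{-(1-s)t}\|f\|_{L^2}^2$, and no exponential rate holds for all smooth functions.
\end{proof}

\end{document}
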